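\documentclass{amsart}

\usepackage{amssymb}
\usepackage{enumerate}
\usepackage[a4paper,margin=2.7cm]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}

\newcommand{\Q}{{\mathbb{Q}}}
\newcommand{\R}{{\mathbb{R}}}
\newcommand{\T}{{\mathbb{T}}}
\newcommand{\Z}{{\mathbb{Z}}}
\newcommand{\cT}{{\mathcal{T}}}
\newcommand{\Ex}{\operatorname{Ex}}
\newcommand{\Conv}{\operatorname{Conv}}
\newcommand{\Intt}{\operatorname{Int}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\veps}{\varepsilon}
\newcommand{\step}[1]{\medskip\noindent\textbf{#1}\par\nopagebreak}

\begin{document}

\title{Smooth Families of Torus Diffeomorphisms without Mode Locking}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
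We construct $C^\infty$ families $\{\Phi_t\}_{t\in[0,1]}$ of
diffeomorphisms of the two-torus in which no two rotation sets are
equal and none is a polygon. For a set of parameters of measure as
close to one as we wish, the rotation set has any prescribed infinite
pattern of edges and extreme points, and its vertices are any
prescribed countable dense subset of the extreme points. In particular,
the totally irrational smooth extreme points, exceptional intervals and
lost measures which Boyland, de Carvalho and Hall found for
homeomorphisms all occur for $C^\infty$ diffeomorphisms, and can occur
in infinite number. We also give a family of homeomorphisms which does
not have the Tal-Zanata property.
\end{abstract}

\maketitle

\section{Introduction}

Let $\Phi$ be a homeomorphism of $\T^2=\R^2/\Z^2$ isotopic to the
identity, with a chosen lift $\tilde\Phi$. Its {\em rotation set}
$\rho(\Phi)$ consists of the limits of the averages
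\[
\frac{\tilde\Phi^{n_i}(z_i)-z_i}{n_i},\qquad z_i\in\R^2,\quad n_i\to\infty.
\]
Requiring the $z_i$ to lie over a compact invariant set~$E$ gives a
subset $\rho(E,\Phi)$. Misiurewicz and Ziemian~\cite{MZ1} proved that
$\rho(\Phi)$ is compact and convex. We are concerned with the case in
which it is a {\em convex body}, that is, has interior.

Boyland, de Carvalho and Hall~\cite{BCH} arrange the study of rotation
sets under four headings: shapes, dynamical representatives,
bifurcations, and prevalence. They treat all four for one continuous
family of homeomorphisms. Off a Cantor set of measure zero, its
rotation sets are rational polygons which are locally constant in the
parameter. The non-polygonal ones have extreme points accumulating
either at one irrational point or at the two ends of an {\em
exceptional interval}. The construction uses inverse limits and gives
no differentiability. The paper ends by asking which features of the
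family are general, and which survive with more smoothness.

We show that the non-polygonal shapes survive in class $C^\infty$, that
they are instances of a much wider range, and that mode locking can be
removed altogether. Write $\Ex(B)$ for the set of extreme points of a
convex body~$B$. An extreme point is a {\em vertex} if it has more than
one supporting line, and {\em smooth} otherwise. An {\em edge} is a
maximal non-trivial segment in $\partial B$. A vector is {\em totally
irrational} if it lies on no line defined over~$\Q$.

\begin{theorem}
\label{thm:main}
Let $B$ be a convex body which is not a polygon, let $D$ be a countable
dense subset of $\Ex(B)$, and let $\veps>0$. There are a family
$\{\Phi_t\}_{t\in[0,1]}$ of diffeomorphisms of $\T^2$ isotopic to the
identity, jointly $C^\infty$ in the parameter and the point, and a
compact set $\cT\subset[0,1]$ of measure greater than $1-\veps$, for
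which the sets $\rho(t)=\rho(\Phi_t)$ have the following properties.
\begin{enumerate}[a)]
\item The sets $\rho(t)$, $t\in[0,1]$, are pairwise distinct, and none
  is a polygon. On $\cT$ they increase with~$t$.
\item For $t\in\cT$ there is a homeomorphism
  $h_t\colon\partial B\to\partial\rho(t)$, moving points by less
  than~$\veps$, which maps $\Ex(B)$ onto $\Ex(\rho(t))$.
\item For $t\in\cT$ the vertices of $\rho(t)$ are the points of
  $h_t(D)$, and they are rational. The other extreme points are smooth
  and irrational. They are totally irrational if $\Ex(B)$ is countable.
\item Let $t\in\cT$, and let $S$ be the image under $h_t$ of an edge
  of~$B$ with neither end in~$D$. Then the line through~$S$ contains no
  rational point. If $E$ is a compact invariant set and
  $\rho(E,\Phi_t)$ meets~$S$, then $\rho(E,\Phi_t)$ contains both ends
  of~$S$.
\end{enumerate}
\end{theorem}

We call the edges in~d) {\em exceptional intervals}, and compare the
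theorem with earlier work under the headings of~\cite{BCH}.

\subsection*{Question I. Shapes}
Kwapisz realized every rational polygon by a $C^\infty$
diffeomorphism~\cite{K1}. Using Denjoy's example he then found a $C^1$
diffeomorphism whose rotation set has two limit extreme points, and
asked whether a $C^\infty$ diffeomorphism can have infinitely many
extreme points~\cite{K2}. Perrot, Boro\'nski and Clark~\cite{PBC} adapt
his example to get four limit extreme points, again in class~$C^1$, and
survey the known shapes.

By~b), every infinite closed subset of a circle is, up to
homeomorphism of the circle, the set of extreme points of a smooth
rotation set. If $\Ex(B)$ has one limit point, omitted from~$D$, we get
the generic type of~\cite{BCH}. If it has two, omitted from $D$ and
bounding an edge, we get their exceptional type. A disk gives strictly
convex rotation sets. A Cantor set $\Ex(B)$, with $D$ avoiding the ends
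of the edges, gives a boundary in which exceptional intervals are dense.
So rational extreme points can be limit extreme points, and irrational
ones can be infinite in number: properties a) and~b) of
\cite[Section~8]{BCH} fail in class $C^\infty$. Some distortion $h_t$ is
unavoidable, since Le Calvez and Tal~\cite{LT} have shown that not every
convex body is a rotation set.

\subsection*{Question II. Representatives}
An ergodic measure is {\em lost}~\cite{GM} if not all points of its
support have the same rotation vector as the measure. Addas-Zanata~\cite{AZ}
proved for $C^{1+\epsilon}$ diffeomorphisms, and Le Calvez and
Tal~\cite{LT} for homeomorphisms, that a measure representing an extreme
point can only be lost if that point is a smooth end of an edge. The
examples of~\cite{BCH} show that this case arises for homeomorphisms.
Part~d) shows that it arises in class $C^\infty$
(Corollary~\ref{cor:lost}).

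\subsection*{Question III. Bifurcations}
In the family of~\cite{BCH} the rotation set is locked on a dense set of
intervals. In ours it is locked nowhere, although it varies continuously
by~\cite{MZ2}. It is also asked in~\cite{BCH} whether the set of extreme
points must jump whenever the rotation set changes (the {\em Tal-Zanata
property}). Proposition~\ref{prop:TZ} gives a family of homeomorphisms
in which it does not.

\subsection*{Question IV. Prevalence}
Rational polygons are generic among rotation sets of
homeomorphisms~\cite{Pas}, and occur at almost every parameter
in~\cite{BCH}. They do not occur at all in our families, and any one
non-polygonal pattern can be made to occupy nearly all of the parameter
interval.

\medskip

In one respect Theorem~\ref{thm:main} gives less than~\cite{BCH}. For
$t\notin\cT$ we determine the boundary of $\rho(t)$ only outside a short
arc, on which parts of it are merely confined to thin triangles.

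\subsection*{Outline of the paper}
We begin with a polygon and repeatedly break its edges by arbitrarily
small perturbations. This is made possible by a structure which we call
a {\em relay}, defined in Section~\ref{sec:prelims}. In
Section~\ref{sec:polygon} we put a relay on every edge of a polygon. The
main step is Section~\ref{sec:split}, where one relay is exchanged for
two. The family is built in Section~\ref{sec:family}, and dynamical
representatives are treated in Section~\ref{sec:reps}.
Section~\ref{sec:questions} contains the Tal-Zanata example and some
questions.

Several ingredients are borrowed. Successive perturbation with rapidly
growing periods is in the spirit of Anosov and Katok~\cite{AK}. That a
slow passage through a parabolic region turns a tiny perturbation into
a large transit map is familiar from Lavaurs~\cite{Lav}, and related
mechanisms produce shears in the work of Berger, Gourmelon and
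Helfter~\cite{BGH}. Our renormalized maps are variants of the
compositions of two shears in~\cite{MZ2}. We bound their orbits by
comparison with monotone maps, as is done for circle
endomorphisms~\cite{ALM}.

\section{Preliminaries}
\label{sec:prelims}

\subsection{Displacements}
Until Section~\ref{sec:questions}, maps of the torus are $C^\infty$
diffeomorphisms isotopic to the identity, with chosen lifts. We draw
orbits in $\R^2\times\Z\subset\R^3$, the point $(z,i)$ being followed by
$(\tilde f(z),i+1)$. Translations by $\Z^3$ carry orbits to orbits. The
{\em displacement} of an orbit segment is the difference of its
endpoints. For $P=(p,q)\in\R^2\times\R$ with $q>0$ we write $[P]=p/q$.
Linear forms on $\R^3$ are evaluated at $v\in\R^2$ by way of $(v,1)$.
Thus a form which is bounded above on all displacements is non-positive
on the rotation set.

\subsection{Gates}
Fix $f$, and a finite union $\Sigma\subset\T^2$ of disjoint smoothly
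embedded closed rectangles.

\begin{defn}[Gate, perturbation]
Let $R$ be a rectangle of $\Sigma$ with coordinates
$(w,\eta)\in[w_-,w_+]\times I$, where $I=[\delta,1-\delta]$ and
$0<\delta<1/10$. Let $b(w)\ge0$ be a smooth function whose zero set is a
non-trivial interval in $(w_-,w_+)$, and let $T$ be the time one map of
$b(w)\partial_w$. We call $R$ a {\em gate} of {\em period} $P\in\Z^3$
if, whenever $z$ and $T(z)$ both lie in a lift of $R$ to
$\R^2\times\Z$, the orbit of $z$ next meets a lift of $\Sigma$ at
$T(z)+P$.

The parts of $R$ before and after the zero set are its {\em incoming}
and {\em outgoing} parts. The first and last fundamental domains of $T$
are its {\em entry} and {\em exit}, and the rest of $R$ is its {\em
body}. If all the rectangles are gates, a {\em perturbation} of $f$ is a
map $f\circ g$, where $g$ is a diffeomorphism equal to the identity
outside the bodies. {\em We do not require $g$ to be small.}
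\end{defn}

An orbit of a perturbation can arrive at a gate only through its entry.
It then returns repeatedly, advancing by $P$ each time up to an error
which does not accumulate, until it reaches the exit, if it ever does.
A segment from entry to exit is a {\em passage}. The map $f$ itself has
no passages.

\subsection{Relays}
Let $(P,P',Z)$ be a basis of $\Z^3$, with dual coordinates $(X,Y,L)$.
Suppose given four gates $R_1,\dots,R_4$ with periods $P,P',P,P'$ and
the same interval~$I$. Choose lifts $\tilde R_i$, and primitives
$\tau_i$ of $1/b_i$ on the incoming and outgoing parts. The lift
$\tilde R_i+XP+YP'+LZ$ is said to have {\em stage} $i+4L$. We give
points of its incoming and outgoing parts the {\em label} $(x,y,k)$,
where
\[
(x,y)=\begin{cases}
(X-\tau_i(w),\ Y+\eta) & \text{if $i$ is odd,}\\
(X+\eta,\ Y-\tau_i(w)) & \text{if $i$ is even.}
\end{cases}
\]
Here $k$ is the stage on the incoming part, and the stage plus one on
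the outgoing part. The label involving $\tau_i$ is {\em longitudinal},
and the one involving $\eta$ is {\em transverse}. Labels are constant
along $f$-orbits within each part. On entries and exits, $(x,y,k/4)$
differs from the linear coordinates by a bounded amount.

A {\em transit} is an orbit segment from an exit of one of the four
gates to its next visit to any of them, which is necessarily at an
entry. If its end labels are $(x,y,k)$ and $(x',y',k')$ with $k'<k$, we
say that it {\em drops} the stages $k',\dots,k-1$.

\begin{defn}[Relay]
The four labelled gates form a {\em relay} if the following hold.
\begin{enumerate}[(R1)]
\item If an exit point has $x,y\in I+\Z$, then its next visit to
  $\Sigma$ is at an entry of the relay with the same label $(x,y,k)$.
\item Every transit of every perturbation has $k'\le k$. If $k'=k$ then
  $x'\ge x$ and $y'\ge y$. If $k'=k-1$ then the integer part of the
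  transverse label strictly increases.
\item There is $M>0$ such that, for every perturbation, every orbit
  segment which avoids the four gates has displacement within $M$ of
  the cone
  \[
  \Omega_M=\{L\le0,\ X\ge ML,\ Y\ge ML\}.
  \]
\end{enumerate}
\end{defn}

So the gates block all progress in the $L$ direction, but if they were
opened, orbits could run through them in turn. By (R2) and (R3) there
is $M_1$ such that every transit satisfies
\begin{equation}
\label{eq:transit}
x'-x\ \ge\ -M_1(k-k')\qquad\text{and}\qquad y'-y\ \ge\ -M_1(k-k').
\end{equation}
Any orbit segment consists of a {\em middle part}, made of passages and
transits, and at most two {\em end pieces} on each side. An end piece
either avoids the four gates or keeps returning to one of them. Since
$P,P'\in\Omega_M$, its displacement is a bounded distance from
$\Omega_M$.

\begin{lemma}
\label{lem:bounds}
Consider a relay, and let $f'$ be a perturbation of $f$.
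\begin{enumerate}[a)]
\item $[P]$ and $[P']$ belong to $\rho(f')$.
\item If $f'=f$ on the gates of the relay, then $L\le0$ on $\rho(f')$.
\item For each large $N$ there is $\gamma>0$ such that, if $f'$ is
  $\gamma$-close to $f$ on the gates of the relay, then $\rho(f')$ lies
  in the wedge
  \[
  W_N=\{X\ge2NL,\ Y\ge2NL\}.
  \]
  Moreover, each passage lasts at least $N$ iterates, and has average
  displacement within $1/N$ of $[P]$ or $[P']$, according to the period
  of the gate.
\item If $L>0$ at some point of $\rho(E,f')$, then orbits in $E$ make
  passages through gates of both periods.
\end{enumerate}
\end{lemma}

\begin{proof}
The fixed points of $T$ on the boundary of a gate are periodic for
every perturbation, which gives~a). In~b) there are no passages, so $L$
is bounded above on displacements. For~d), there are segments along
which $k$ increases by an arbitrarily large amount, and $k$ increases
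only at passages, one step at a time.

For~c), the number of returns in a passage tends to infinity as
$\gamma\to0$, since $T$ fixes the zero set of~$b$. This gives the last
statement. Take $N\ge\max(M,3M_1)$, and put
$\xi=x-N\lfloor k/2\rfloor$. A transit which drops $a\ge1$ odd stages
has $k-k'\le3a$, so it does not decrease $\xi$, by~\eqref{eq:transit}.
Nor do the other transits, by~(R2). Passages at even stages preserve
$\lfloor\xi\rfloor$, and those at odd stages increase $\xi$ if $\gamma$
is small. Hence $X-2NL$ is bounded below on middle parts. It is also
bounded below on end pieces, being non-negative on $\Omega_M$. The
argument for $Y$ is the same.
\end{proof}

The sides of $W_N$ pass through $[P]$ and $[P']$, and $W_N$ tends to the
half-plane $L\le0$ as $N\to\infty$.

\begin{defn}[Configuration]
A {\em configuration} $(f,\Sigma,K)$ consists of a convex polygon $K$
and, for each of its edges, a relay for which $[P]$ and $[P']$ are the
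ends of the edge and $L\le0$ on~$K$. The gates of these relays are
disjoint, and their union is~$\Sigma$.
\end{defn}

By Lemma~\ref{lem:bounds} and convexity, $\rho(f)=K$ for every
configuration.

\section{Relays on the edges of a polygon}
\label{sec:polygon}

\begin{prop}
\label{prop:base}
The vertices of any convex polygon can be moved by arbitrarily small
amounts so that it becomes the polygon of a configuration.
\end{prop}

\begin{proof}
We obtain $f$ as a return map of a flow on $\T^3$.

\step{Step 1: Bases and cones}
Let $A$ and $A'$ be independent primitive vectors of $\Z^3$. In a
suitable basis, $A=(1,0,0)$ and $A'=(a,d,0)$ with $a,d$ coprime. Let $p$
be a large prime and $Q=(q_1,q_2,\pm p)$. Both $(A,Q)$ and $(A',Q)$
extend to bases if $p$ divides neither $q_2$ nor $dq_1-aq_2$, and this
can be achieved by changing $q_2$ and $q_1$ by at most one. So such
vectors $Q$ have dense directions. Make the vertices rational and then
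replace them one at a time in this way. We get a polygon $K$ in which
the primitive vectors $P,P'$ of the ends of each edge $e$ extend to a
basis $(P,P',Z_e)$, with $L\le0$ on~$K$.

Add $N(P+P')$ to each $Z_e$, with the same large $N$ for all edges. Then
$Z_e$ has positive last coordinate. In the coordinates of~$e$, the other
vertices and the other $Z_{e'}$ have $L<0$, and hence $X,Y>0$ when $N$
is large. For some $c>0$ they therefore lie in the interior of the cone
\[
\Omega_e=\{L\le0,\ X\ge c|L|,\ Y\ge c|L|\},
\]
which also contains $P$ and $P'$.

\step{Step 2: A model vector field for each edge}
Fix $e$ and any $I=[\delta,1-\delta]$ as above. Put $l=4L$, and let
$\sigma>0$ be small. Let $b(l)\ge0$ be smooth and $1$-periodic,
vanishing exactly on the {\em slabs} $|l-k|\le\sigma$, $k\in\Z$. Off the
odd slabs, choose a smooth $2$-periodic function $\alpha(l)$ with
$\alpha'\ge0$, such that $\alpha=0$ for $|l|\le1-3\sigma$ and
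$\alpha'=1/b$ within $2\sigma$ of an odd integer. Note that $|\alpha|$
tends to infinity at the odd slabs.

Let $\zeta$ be a diffeomorphism of $\R$ commuting with unit translation,
with $\zeta(0)=0$ and $\zeta(I)\subset[0,\sigma^2]$. Let
$\chi\colon\R\to[0,1]$ be smooth, zero near $0$, and one outside
$[-2,2]$, with $|\chi'|\le1$. The function
\[
G(x,a)=a+\zeta(x)+\chi(a)\,(x-\zeta(x))
\]
has $\partial_xG>0$ and $\partial_aG\ge0$. Define $x$ off the odd slabs,
and $y$ off the even slabs, by
\[
X=G(x,\alpha(l)),\qquad Y=G(y,\alpha(l+1)).
\]
Both $x$ and $y$ are non-decreasing in the directions of $\Omega_e$.

Let $V_e$ be the vector field which has $\dot l=b(l)$ and has $x$ and
$y$ as first integrals. It has $\dot X\ge0$ and $\dot Y\ge0$. Close to
an odd slab it equals $P+\frac14b(l)Z_e$, and close to an even slab it
equals $P'+\frac14b(l)Z_e$. These formulae extend it across the slabs to
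a smooth nowhere zero field on $\T^3$.

Consider the points which have $y\in I+\Z$ and $l$ within $3\sigma$ of
an odd integer, or $x\in I+\Z$ and $l$ within $3\sigma$ of an even
integer, or both $x,y\in I+\Z$. They lie within $O(\sigma)$ of a set
$\Theta_e\subset\T^3$ which does not depend on~$\sigma$. This set is the
union of five closed lines: $\{X=Y=0\}$, the two lines
$\{Y=0,\ l\text{ odd}\}$, and the two lines $\{X=0,\ l\text{ even}\}$.

\step{Step 3: The map and its gates}
Translate the models generically, so that the sets $\Theta_e$ are
disjoint. Using a partition of unity independent of~$\sigma$, form a
convex combination $V$ of the fields $V_e$ which equals $V_e$ near
$\Theta_e$. For each $e$, the field $V$ takes values in
$\R_{\ge0}V_e+\Omega_e$. Its last coordinate is positive, so it has a
return map $f$ to $\T^2\times\{0\}$, with a natural lift.

For $k=1,3$ take the cross-section
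$\{X=\text{const},\ |l-k|\le\sigma_1,\ y\in I\}$, close to a point where
the corresponding line meets $\T^2\times\{0\}$. If $\sigma_1>\sigma$ is
close enough to $\sigma$, its return map is the time one map of
$b(l)\partial_l$, and $x=X-\alpha(l)$ on it, with $\alpha'=1/b$. Do the
same for $k=2,4$, exchanging the coordinates. Sliding these small
rectangles along the flow into $\T^2\times\{0\}$ gives four gates, whose
labels are the functions $x$ and~$y$. Property (R1) holds because an
orbit with $x,y\in I+\Z$ stays where $V=V_e$.

\step{Step 4: Properties (R2) and (R3)}
Orbits of a perturbation follow the flow, except that they may jump
within the cross-sections. Consider a passage through a gate of another
edge~$e'$. Its displacement is the sum of a non-negative multiple of the
period, a multiple at least $\sigma/2$ of $Z_{e'}$, and a multiple at
most $\sigma^2$ in modulus of the other end of~$e'$. For small $\sigma$
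this lies in $\Omega_e$. Replace each such passage by a straight
segment. A segment avoiding the gates of $e$ then becomes a path with
velocity in $\R_{\ge0}V_e+\Omega_e$, apart from incomplete passages at
its ends, whose displacements are a bounded distance from $\Omega_e$.

Along such a path $X$ and $Y$ do not decrease, $l$ cannot increase past
any point of a slab, and $x$ and $y$ do not decrease where they are
defined. This gives (R3), and the first two statements of~(R2). Suppose
that a transit drops just one stage, say an odd one. Then $y$ is defined
all along it, and it crosses the odd slab downwards. In that slab its
velocity lies in $\Omega_e$, so $Y=\zeta(y)$ increases by at least
$c\sigma/2>\sigma^2$. Hence $y$ moves on to a later translate of~$I$.
\end{proof}

\section{Splitting an edge}
\label{sec:split}

\subsection{Opening a gate}

\begin{lemma}
\label{lem:open}
Let $R$ be a gate of a relay, $J\subset\Intt I$ a compact interval, and
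$u\colon J\to\Intt I$ an increasing smooth embedding. Let
$\kappa\colon I\to[0,1]$ and $\varphi\colon I\to[0,\infty)$ be smooth,
with $\kappa=0$ outside~$J$. For every large real $n$ there is a
perturbation $f\circ g$, with $g$ supported in the body of $R$ and
$g\to\id$ in $C^\infty$ as $n\to\infty$, such that the following hold.
\begin{enumerate}[a)]
\item An orbit entering at $\eta$ makes a passage if and only if
  $\kappa(\eta)>0$. It then exits at $u(\eta)$, and its longitudinal
  label increases by at least $n+\varphi(\eta)$, with equality if
  $\kappa(\eta)=1$.
\item $g$ is the identity on the first three fundamental domains of $T$
  in the body.
\item Let $\kappa=\varphi=0$ on a non-trivial compact interval
  $J'\subset J$. Then the body contains a gate $R'$ for $f\circ g$, with
  the same period and with transverse coordinate $\eta\in J'$ (which we
  may reparameterize). It is met by exactly those orbits which enter $R$
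  at points of~$J'$, and an orbit leaving $R'$ at $\eta$ leaves $R$ at
  $u(\eta)$. Up to constants, its longitudinal labels are those with
  which orbits enter and leave~$R$. After any perturbation in the body
  of~$R'$, a passage of $R$ which meets $R'$ increases the longitudinal
  label by at least $n+11$.
\end{enumerate}
\end{lemma}

\begin{proof}
Rescale $w$ so that the zero set of $b$ is $[0,4]$. Let
$I_1\subset\Intt I$ be a compact interval containing $J\cup u(J)$ in its
interior. Choose a product cutoff $\beta(w,\eta)$ equal to $1$ on
$[0,4]\times I_1$ and supported very close to this set. Let
$\omega(w)\ge0$ be supported in $(0,1)$ with integral~$1$. Let
$\nu(w)\in[0,1]$ be supported in $(1,2)$ and equal to $1$ exactly on a
non-trivial interval. Let $W$ be supported in $(3,4)\times I_1$, and
such that the holonomy of $\partial_w+W\partial_\eta$ extends~$u$. For
small $\mu>0$, let $T_\mu$ be the time one map of
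\[
\left(b(w)+\mu\,\beta(w,\eta)\,
\frac{1-(1-\kappa(\eta))\,\nu(w)}{1+\mu\,\varphi(\eta)\,\omega(w)}\right)
\partial_w+\mu\,W(w,\eta)\,\partial_\eta ,
\]
and put $g=T^{-1}\circ T_\mu$. Then $g\to\id$ in $C^\infty$ as
$\mu\to0$. Since the $T$-orbits take infinitely long to approach
$[0,4]$, the map $g$ is supported in the body and satisfies~b) if the
support of $\beta$ is small enough.

If $\kappa(\eta)=0$, the field vanishes where $\nu=1$, and the orbit is
stopped. Otherwise the longitudinal label increases by a constant plus
the flow time across the support of~$\beta$. The total is
\[
S(\mu)+\varphi(\eta)+\frac1\mu\int_1^2
\left(\frac1{1-(1-\kappa(\eta))\nu(w)}-1\right)dw,
\]
where $S$ is continuous, independent of $\eta$, and tends to infinity as
$\mu\to0$. Choosing $\mu$ with $S(\mu)=n$ gives~a).

For~c), take $R'=[w_1,w_2]\times J'$, where $[w_1,w_2]$ is a
neighborhood of $\{\nu=1\}$ in $(1,2)$. The field there is
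$\mu(1-\nu(w))\partial_w$. The flow times from the entry of $R$ to
$w_1$, and from $w_2$ to the exit of~$R$, do not depend on $\eta\in J'$,
which gives the statement about labels. The first of these times is as
large as we like if $w_1$ is close to $\{\nu=1\}$, which gives the last
statement.
\end{proof}

\subsection{One relay becomes two}

\begin{prop}
\label{prop:split}
Let $(f,\Sigma,K)$ be a configuration, and let $e$ be an edge whose
relay has basis $(P,P',Z)$. For all large integers $n,n'$, and
\[
Q=Z+2nP+2n'P',
\]
there is a configuration $(f\circ g,\Sigma_1,K_1)$ with
$K_1=\Conv(K\cup\{[Q]\})$. The map $g$ is supported in the bodies of the
relay of~$e$, and $g\to\id$ in $C^\infty$ as $n,n'\to\infty$. The relays
of the other edges are unchanged. The gates of the two new relays lie in
the bodies of the relay of~$e$.
\end{prop}

\begin{proof}
For large $n,n'$, the polygon $K_1$ has the vertices of $K$ together
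with~$[Q]$. Since $\Sigma_1$ will lie in $\Sigma$, every perturbation of
$f\circ g$ relative to $\Sigma_1$ will be a perturbation of $f$. The
other relays will therefore remain relays, and we need only construct
the two new ones.

After the gates are opened, an orbit will be described by two
coordinates $s$ and $r$, which count its delay in periods of $P$ and of
$P'$. Each can decrease only under a map $U$ with intervals of fixed
points, and these intervals produce the gates of period~$Q$. In one new
relay $r$ decreases while $s$ rests in such an interval, and in the
other the roles are reversed. We use two intervals in each period, so
that the relays can cross without sharing a gate.

\step{Step 1: One-dimensional data}
Choose $\delta<\delta'<1/10$ and put $I'=[\delta',1-\delta']$. For
$j\in\Z$ let $F_j=[\frac j2-\frac1{100},\frac j2+\frac1{100}]$, and let
$A_j$ be the open interval between $F_j$ and $F_{j+1}$. Choose a
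decreasing diffeomorphism $\theta\colon A_0\to\R$, repeated on each
$A_j$ with period $1/2$, such that $1/\theta'$ extends smoothly by zero
over the~$F_j$. The time one map $U$ of this vector field fixes the
$F_j$ pointwise and satisfies
\[
U\le\id,\qquad \theta\circ U=\theta+1 .
\]
Since $A_0$ has length greater than $4\delta$, we can arrange that it
contains a closed interval $\Gamma_0$, on which $|\theta-2|<\delta'$,
such that $\Gamma_0$ and $U(\Gamma_0)$ are both longer than $2\delta$.
Put $\Gamma=\Gamma_0+\Z$ and
\[
C_j=A_j\cap\{0\le\theta\le1\},\qquad
O_j=\big(A_{j-1}\cap\{\theta\le-5\}\big)\cup F_j\cup
\big(A_j\cap\{\theta\ge5\}\big).
\]
The $O_j$ are disjoint compact intervals. The {\em tolls} of $F_j$ are
the intervals $A_j\cap\{3\le\theta\le4\}$ and
$A_{j-1}\cap\{-3\le\theta\le-2\}$. A {\em core point} is a point with
$\theta\in I'+\Z$.

Choose smooth $1$-periodic functions $\kappa,\kappa^*$ with values in
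$[0,1]$ and $\varphi_0,\varphi_1\ge0$ as follows.
\begin{itemize}
\item $\kappa=0$ on $\Gamma$, and $\kappa^*=0$ on $\Gamma$ and on all
  the $C_j$.
\item $\varphi_\iota=1/2$ on the tolls of those $F_j$ with
  $j\equiv\iota\pmod2$.
\item On every $O_j$, and at all core points not already covered,
  $\kappa=\kappa^*=1$ and $\varphi_\iota=0$.
\end{itemize}

As $\delta<\delta'$, there is a diffeomorphism $H$ of $\R$, commuting
with unit translation, such that $\Intt H(\Gamma_0)\supset[-\delta,\delta]$
and $\Intt H(F_0)\supset I'-1$. Define the {\em lanes}
\[
\Lambda_j=H^{-1}(I'-1)+j/2\ \subset\ \Intt F_j .
\]
Finally put
\[
H_1=\id+c,\qquad H_2=H_3=H,\qquad H_4=U+c',\qquad H_{k+4}=H_k,
\]
with $c,c'$ chosen so that $\Intt H_k(\Gamma_0)\supset[-\delta,\delta]$
for all~$k$. None of these choices depends on $n$ or~$n'$.

\step{Step 2: The opened relay}
Define the {\em state} $(s,r,k)$ of a point with label $(x,y,k)$ by
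\[
x=H_{k+1}(s)+n\lfloor k/2\rfloor,\qquad
y=H_k(r)+n'\lfloor(k-1)/2\rfloor .
\]
Translations by $P$, $P'$ and $Q$ add $1$ to $s$, to $r$ and to $k/4$
respectively, and do nothing else. If $s\notin\Gamma$ then
$x\in\Intt I+\Z$, and similarly for $r$ and~$y$.

Apply Lemma~\ref{lem:open} to each of the four gates. Take $J$ to
correspond to the closed interval between $\Gamma_0$ and $\Gamma_0+1$,
and take $u$ to be the change of chart which preserves the transverse
one of $s,r$. As functions of that coordinate, use the cutoffs
$\kappa^*,\kappa^*,\kappa,\kappa$ and the delays
\[
n,\qquad n',\qquad n+c-c'+\varphi_1,\qquad n'+c-c'+\varphi_0 .
\]
This defines $g$. Passages then act on states as follows.
\begin{equation}
\label{eq:table}
\begin{array}{c|c|c}
\text{stage mod }4&\text{passage occurs if}&\text{new value of }(s,r)\\
\hline
1&\kappa^*(r)>0&(\ge s,\ r)\\
2&\kappa^*(s)>0&(s,\ \ge r)\\
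3&\kappa(r)>0&(\ge Us+\varphi_1(r),\ r)\\
4&\kappa(s)>0&(s,\ \ge Ur+\varphi_0(s))
\end{array}
\end{equation}
Equality holds when the cutoff is~$1$. Transits satisfy the following
rules for large $n,n'$.
\begin{enumerate}[(T1)]
\item If $s,r\notin\Gamma$, the state is unchanged and no other gate is
  met.
\item Neither $s$ nor $r$ decreases. Dropping an odd stage increases $s$
  by at least~$10$, and dropping an even stage increases $r$ by at
  least~$10$. Any drop carries both $s$ and $r$ past a point
  of~$\Gamma$.
\end{enumerate}
Here (T1) is (R1). For (T2), if $a\ge1$ odd stages are dropped
then~\eqref{eq:transit} gives $s'-s\ge(n-3M_1)a-O(1)$. If none is
dropped, then either $k'=k$, or a single even stage is dropped. In the
first case $s'\ge s$ by~(R2). In the second, $s\notin\Gamma$ since a
passage has just been made, and $x$ moves to a later translate of~$I$,
so $s$ increases past a point of $\Gamma$. The same applies to~$r$.

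\step{Step 3: The new gates}
The {\em left} relay will have basis $(P,Q,-P')$, whose dual coordinates
agree with $(s,k/4,-r)$ up to bounded error. The {\em right} relay will
have basis $(P',Q,-P)$. Each has two gates of each of the following
kinds.

Lemma~\ref{lem:open}c) provides gates of period $P$ in $R_1$, met when
$r$ is a core point of some $C_j$. These belong to the left relay. It
also provides gates of period $P'$ in $R_2$, met when $s$ is a core
point of some $C_j$. These belong to the right relay.

The gates of period $Q$ are the {\em boxes} of states
\[
\Lambda_i\times O_j\quad(i\equiv j\bmod2)\ \text{ for the left},\qquad
O_i\times\Lambda_j\quad(i\not\equiv j\bmod2)\ \text{ for the right}.
\]
There are four modulo $\Z^2$, and they are disjoint. We realize each as
a rectangle in the part of the body of $R_1$ where $g=\id$, given by
Lemma~\ref{lem:open}b). This is possible because its range of $x$ has
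length less than one. An orbit entering $R_1$ with its state in a box
then meets the rectangle exactly once on its way through.
By~\eqref{eq:table} and~(T1), a state $(s,r,k)$ in a left box is carried
to $(s,Ur,k+4)$ without meeting another new gate. So the box is a gate
of period~$Q$, with $w=-r$ and with $\theta$ as primitive of $1/b$. The
same holds for the right boxes.

From now on we treat the left relay. For the right one, exchange $s$
with~$r$, stage~1 with stage~2, and stage~3 with stage~4; use even $j$
in place of odd $j$ in the definition of {\em special} below; and take
$m=\lfloor k/4\rfloor$. The argument is unaffected, since it uses only
that the other three stages lie between consecutive applications of $U$
to~$r$, and not their order.

Call $j$ {\em special} if it is odd, so that the tolls of $F_j$ act
on~$s$. Give the new stage $-2j-1$ to the $P$-gate at $C_j$, and $-2j$
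to the $Q$-gate at $O_j$. Thus the new stages increase as $r$ decreases.
Define the new labels $(x^*,y^*,k^*)$ by
\[
y^*=m-\theta(r),\qquad m=\lfloor(k-1)/4\rfloor,
\]
and by $x^*=H(s)$, with two exceptions. When $j$ is special, put
$x^*=H(s-\frac12)$ on the $Q$-gate at $O_j$, and $x^*=H(s)-1$ on the
incoming part of the next $P$-gate, at $C_{j-1}$. On the incoming and
outgoing parts of a $P$-gate, $s$ refers to the state with which the
orbit enters and leaves $R_1$, respectively. By
Lemma~\ref{lem:open}c), these labels have the form required of a relay
with transverse interval~$I'$.

\step{Step 4: Property (R1)}
At an exit with $x^*,y^*\in I'+\Z$, the coordinate $s$ lies in a lane
and $r$ is a core point. This remains so, and all the inequalities
in~\eqref{eq:table} are equalities. In each cycle of four stages $r$ is
replaced by $Ur$, so $y^*$ is constant. The coordinate $s$ is constant,
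except that it increases by $1/2$ in the one cycle during which $r$ lies
in a toll of a special $F_j$. The orbit meets no right gate, since $r$
is not in a lane and $s$ is not in any~$C_j$. It therefore arrives at
the next left gate, and the exceptions in the definition of $x^*$
exactly cancel the tolls.

\step{Step 5: Orbits of perturbations}
Take any perturbation relative to $\Sigma_1$, and an orbit segment which
avoids the left gates, except perhaps at its ends. Rules (T1) and (T2)
still hold. The right gates add two possibilities to~\eqref{eq:table}.
\begin{enumerate}[(J1)]
\item A state in a right box $O_i\times\Lambda_j$ may be moved within
  that box.
\item An orbit with $s\in C_i$ may pass stage~2. Then $s$ stays in
  $C_i$, and $r$ increases by at least~$10$.
\end{enumerate}
We record three consequences.
\begin{enumerate}[(A)]
\item {\em $r$ never crosses an end of any $F_j$ downwards.} Indeed, $U$
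  fixes these points, and (J1) keeps $r$ in a lane.
\item {\em While $r\in A_{j-1}\cup F_j\cup A_j$, the coordinate $s$
  never crosses downwards a point of any $F_i$ with
  $i\equiv j\pmod 2$.} Indeed, $U$ fixes such a point, and it lies in
  none of the intervals within which (J1) or (J2) can move~$s$.
\item {\em Let $\Delta=A_j\cap\{i\le\theta\le i+1\}$, where $i\in\Z$. If
  $r$ goes from above $\Delta$ to below it, then the orbit passes stages
  1 and~3 (mod~4) with $r\in\Delta$.}
\end{enumerate}
To prove (C), consider the first time that $r$ falls below $\Delta$.
This happens at a passage of stage~4, entered with $r\in\Delta$. There
was an earlier such passage, since $r$ began above $\Delta$; take the
last one. Between the two, $r$ is at least $\min\Delta$, and can
decrease only within a lane. It therefore lies in $\Delta$ throughout.
By (T2) no even stage is dropped, so stages 1, 2 and~3 are all passed.

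Stage~1 cannot be passed with $r\in C_j$ without meeting a left gate. So
(C) shows that {\em $r$ cannot go from above $C_j$ to below it}.

\step{Step 6: Property (R3)}
Decompose the segment with respect to the old relay. If $2n,2n'>M+1$,
then in the linear coordinates corresponding to $(s,r,k/4)$, the cone
$\Omega_M$ lies in $\{s\ge0,\ r\ge0,\ k/4\ge-r\}$. This deals with the
end pieces.

Along the middle part, the index $j$ for which $r\in F_j\cup A_j$ does
not decrease, by~(A). Let $d\ge0$ be its total increase, so that $r$
increases by $d/2+O(1)$. By (B), $s$ decreases by at most $1$ while $j$
is constant, and it decreases by at most $1$ at each change of~$j$. So
$s$ decreases by at most $2d+1$. A passage followed by a transit which
drops $a$ even stages decreases $k$ by at most $2a$. Such a transit
increases $r$ by at least $(n'-3M_1)a-O(1)$ if $a\ge1$, and so increases
$j$ by at least~$a$. Hence $k$ decreases by at most $2d+O(1)$. These
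bounds give (R3) for the basis $(P,Q,-P')$.

\step{Step 7: Property (R2)}
Consider a transit of the left relay, starting with $r\in A_j$. By (A)
it cannot cross $F_j$. If it starts from the $Q$-gate at $O_{j+1}$, it
cannot cross $C_j$ either. Hence $k^*$ does not increase.

\smallskip
{\em Suppose that $k^*$ is unchanged.} The transit runs from $O_{j+1}$
to $C_j$, or from $C_j$ to $O_j$. By~(A), $r$ stays in $A_j$. So no even
stage is dropped, and neither (J1) nor (J2) occurs. The integer $m$
changes only at passages of stage~4, where it increases by one while
$\theta(r)$ increases by at most one. At all other times $r$ does not
decrease. Hence $y^*$ does not decrease.

Let $s^-\le s\le s^+$ be the nearest points of $\bigcup F_i$ below and
above~$s$. These are non-decreasing functions of~$s$ which are invariant
under $U$ and commute with translation by $1/2$. So neither decreases
along the transit. If the $Q$-gate involved is special, then the transit
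crosses one of its tolls, and by (C) both $s^-$ and $s^+$ increase by at
least $1/2$. At the $Q$-gate end of the transit, $s=s^-=s^+$. Use $s^-$
if that end is the start, and $s^+$ if it is the finish. We find that
$s$ does not decrease overall, and that it increases by at least $1/2$
in the special case. Hence $x^*$ does not decrease.

\smallskip
{\em Suppose that the transit runs from $C_j$ back to $C_j$.} Again $r$
stays in $A_j$, so no even stage is dropped and $m$ does not decrease.
If $m$ were unchanged, there would be no passage of stage~4, and $r$
would be non-decreasing. But the orbit must drop a stage in order to
re-enter $R_1$. By (T2) this carries $r$ past a point of $\Gamma$, and
so out of~$C_j$. Hence $m$ increases, and so does $\lfloor y^*\rfloor$.

\smallskip
{\em Suppose that the transit runs from $O_{j+1}$ back to $O_{j+1}$.} It
starts with $r\in A_j$ and finishes with $r\in A_{j+1}$, so (B) applies
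throughout. Let $\Lambda_i$ be the starting lane. If the transit does
not finish in a later lane, then (B) shows that $s\in\Lambda_i$
throughout. There $\kappa(s)=\kappa^*(s)=1$ and $\varphi_0(s)=0$. As
long as $r\in A_j$ and $r\ge\min C_j$, we also have $r\notin\Gamma$, so
by (T1) and~\eqref{eq:table} the only changes in $r$ are applications
of~$U$. Since $r$ cannot cross $C_j$, it stays in $A_j$, a
contradiction. Hence $\lfloor x^*\rfloor$ increases.

\smallskip
The last two cases are the only ones in which $k^*$ falls by one, so
(R2) holds.
\end{proof}

\section{Rotation sets of a family of torus diffeomorphisms}
\label{sec:family}

We now prove Theorem~\ref{thm:main}, except for the last statement
of~d). We first construct a single diffeomorphism, and then introduce
the parameter.

\subsection{A tree of edges}
Parameterize $\partial B$ counterclockwise by arc length. Choose a
finite set $D_0\subset D$ which is very dense in $\Ex(B)$.
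Proposition~\ref{prop:base} gives a configuration $(f_0,\Sigma_0,K_0)$
whose vertices are very close to the points of $D_0$. Let
$h_0\colon\partial B\to\partial K_0$ send the points of $D_0$ to these
vertices, and be affine on the arcs between them. We can assume that
$h_0$ moves points by less than $\veps/2$.

Enumerate $D$, starting with $D_0$. We construct a tree of edges, whose
roots, of depth~$0$, are the edges of $K_0$. Each edge $e$ has an arc
$J_e\subset\partial B$, and its {\em velocity} $v(e)$ is the derivative
of the affine map from $J_e$ onto~$e$. It also has a relay, in the
configuration obtained by splitting just its ancestors.

If the interior of $J_e$ meets $D$, we divide $J_e$ at the first such
point~$d$, and split $e$ by Proposition~\ref{prop:split}. Call the
resulting perturbation $g_e$. Letting $n,n'\to\infty$ with a suitable
ratio makes the new vertex tend to the image of $d$ in~$e$. The
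velocities of the two children then tend to $v(e)$, and $g_e$ tends to
the identity. Every point of $D$ is eventually used. Let $K_m$ be the
polygon formed by the edges of depth $m$ and the unsplit edges of
smaller depth, and let $h_m\colon\partial B\to\partial K_m$ be the
corresponding piecewise affine map.

When an edge $e$ of depth $m$ is created, we give it a {\em tolerance}
$\beta(e)>0$. A map $J_e\to\R^2$ with the same ends as $e$ is {\em
admissible} if its difference quotients lie within $\beta(e)$ of $v(e)$.
We make the following requirements, each of which can be met by making
the choices in turn sufficiently small.
\begin{enumerate}[i)]
\item The children of $e$ have velocities within $\beta(e)/2$ of $v(e)$,
  and tolerances less than $\beta(e)/2$. For roots, admissible maps are
  within $\veps/2$ of $h_0$.
\item When a vertex is created, any vectors within the tolerances of the
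  two adjacent velocities are non-zero and turn strictly to the left.
\item No chord of an admissible map, extended to a line, contains a
  rational point of norm and denominator at most~$m$, unless that point
  lies on the line through~$e$.
\item If $\Ex(B)$ is countable, enumerate the pairs $(x,\lambda)$, with
  $x\in\Ex(B)-D$ and $\lambda$ a rational line. When $e$ is split, we
  require $h_{m+1}(x)\notin\lambda$ for those of the first $m$ pairs
  which have $x\in J_e$. This excludes only finitely many lines of
  positions for the new vertex. The tolerances of the children are so
  small that these conditions persist.
\item Choose $N\ge m$ so large that the sides of the wedge $W_N$ of $e$
  have directions permitted by $\beta(e)$, and that within the disk of
  radius $m$ the wedge extends less than $1/(m+1)$ beyond the line
  through~$e$. The total perturbation made by $e$ and its descendants is
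  so small that Lemma~\ref{lem:bounds}c) applies with this~$N$.
\end{enumerate}
Finally, take the $g_e$ so close to the identity that their composition
with $f_0$, in order of depth, converges in $C^\infty$ to a
diffeomorphism~$\Phi$. The maps $g_e$ of unrelated edges have disjoint
supports. So for every edge~$e$, the map $\Phi$ is a perturbation of the
configuration of~$e$, and Lemma~\ref{lem:bounds} applies to it.

\subsection{The limit}
By~i), the $h_m$ converge uniformly to a map $h$ which is admissible on
every $J_e$, and which moves points by less than~$\veps$. By~ii), the
$K_m$ form an increasing sequence of convex polygons. Let $K$ be the
closure of their union. Then $h$ is a monotone parameterization of
$\partial K$ which is constant on no interval, and so is a
homeomorphism.

\begin{lemma}
\label{lem:limit}
$\rho(\Phi)=K$.
\end{lemma}

\begin{proof}
Lemma~\ref{lem:bounds}a) and convexity give $K\subset\rho(\Phi)$. Let
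$v\notin K$. For every $m$, the point $v$ lies beyond the line through
some edge of $K_m$, by a distance which is bounded below independently
of~$m$. If one of these edges is never split, then $v\notin\rho(\Phi)$
by Lemma~\ref{lem:bounds}b). Otherwise the edge has depth~$m$, and for
large $m$ we have $v\notin\rho(\Phi)$ by~v).
\end{proof}

If $d\in D$, then $h(d)$ is rational, and it is a vertex by~ii). Since
the set of extreme points of a planar body is closed, all of $h(\Ex(B))$
is extreme.

Next let $J$ be an edge of~$B$. The arcs $J_e$ containing it are nested.
Either the last of them is never split, or their tolerances tend to
zero. In both cases $h$ is affine on~$J$. Hence $h(\Ex(B))=\Ex(K)$.

Let $x\in\Ex(B)-D$. It lies in the interior of the arcs of an infinite
sequence of edges $e_m$, whose tolerances tend to zero. So $h$ has a
non-zero derivative at~$x$, and $h(x)$ is smooth. Since $e_m$ is split,
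$h(x)$ lies strictly beyond the line through $e_m$. It is therefore
irrational by~iii). It is totally irrational when iv) applies.

Finally, let $J$ be an edge of $B$ with neither end in~$D$. It lies in
the interior of the arcs of an infinite sequence of edges $e_m$. Both
ends of these arcs change infinitely often, and converge to the ends
of~$J$. By~iii), a rational point on the line through $h(J)$ would lie
on the lines through all but finitely many of the $e_m$. Consecutive
lines meet only at a common vertex, so the point would be an end of all
but finitely many $e_m$, which is impossible.

Thus $\Phi$ satisfies b), c), and the first statement of~d).

\subsection{The parameter}
Since $\Ex(B)$ is infinite, there is a strictly monotone convergent
sequence $d_1,d_2,\dots$ in $D$, contained in an arbitrarily short arc
which misses $D_0$. Choose the enumeration of $D$ so that $d_{2m-1}$ and
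$d_{2m+1}$ precede all the points of $D$ between them. Then the tree
contains edges $\hat e_m$ whose arcs are $[d_{2m-1},d_{2m+1}]$, and each
of these is due to be split.

Carry out the construction without splitting the $\hat e_m$, and call
the resulting map~$\Psi$. Above each $\hat e_m$ carry it out twice,
obtaining total perturbations $g_{m,1}$ and $g_{m,0}$ supported in the
bodies of its relay. For $g_{m,0}$ use so small a tolerance that the
resulting arc lies, apart from its ends, strictly inside the triangle
spanned by $\hat e_m$ and the first new vertex of $g_{m,1}$.

Let $(c_m)$ be dense in $[0,1]$, and let $T_m$ be the open interval of
length $2^{-m-1}\veps$ centered at~$c_m$. Choose smooth functions
$\lambda_m\colon\R\to[0,1]$, equal to $0$ to the left of $T_m$ and to
$1$ to its right. Put $\cT=[0,1]-\bigcup T_m$ and, working with lifts,
\[
\Phi_t=\Psi\circ\Big(\id+\sum_{m\ge1}\big[(1-\lambda_m(t))(g_{m,0}-\id)
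+\lambda_m(t)(g_{m,1}-\id)\big]\Big).
\]
The terms of the sum have disjoint supports. We take $g_{m,0}$ and
$g_{m,1}$ so close to the identity that the $m$th term has $C^m$ norm at
most $2^{-m-2}$, as a function of $t$ and the point together, and that
v) holds for $\hat e_m$ and its ancestors for all~$t$. Then $\{\Phi_t\}$
is a $C^\infty$ family of diffeomorphisms.

For $t\in\cT$, the map $\Phi_t$ is one of those constructed above, and
so satisfies b), c), and the first statement of~d). By the choice of the
two arcs above each $\hat e_m$, the sets $\rho(t)$ increase with
$t\in\cT$.

Now let $t$ be arbitrary. Lemma~\ref{lem:bounds} permits any
perturbation in the other relays, so it still applies to every edge in
use, apart from the descendants of those $\hat e_m$ with $t\in T_m$. The
proof of Lemma~\ref{lem:limit} shows that $\rho(t)$ lies between two
convex sets. In the smaller one these $\hat e_m$ are left unsplit. In
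the larger one each is replaced by the two sides of its wedge, which are
treated as unsplit edges. The two sets have the same boundary elsewhere,
and by ii) and~v) the ends of every $\hat e_m$ are vertices of both. So
$\rho(t)$ is not a polygon.

If $t<t'$, then some $T_m$ lies between them. Over $\hat e_m$, the
boundary of $\rho(t)$ is the arc given by $g_{m,0}$, while that of
$\rho(t')$ is the arc given by $g_{m,1}$. Hence $\rho(t)\ne\rho(t')$,
which proves~a).

\section{Dynamical representatives of exceptional intervals}
\label{sec:reps}

We complete the proof of Theorem~\ref{thm:main}d). Let $t\in\cT$, let
$S=h_t(J)$ be an exceptional interval, and let $e_m$ be the edges whose
arcs contain~$J$. Suppose that $\rho(E,\Phi_t)$ meets~$S$. The form $L$
of $e_m$ is positive on~$S$. By Lemma~\ref{lem:bounds}d), orbits in $E$
pass through gates of both periods of the relay of $e_m$. By~v), the set
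$E$ therefore contains orbit segments of length at least~$m$ whose
average displacements are within $1/m$ of either end of $e_m$. These
ends converge to the ends of~$S$, which consequently belong to
$\rho(E,\Phi_t)$. \qed

\begin{corollary}
\label{cor:lost}
Let $t\in\cT$, and let $v$ belong to an exceptional interval of
$\rho(t)$. There is no compact invariant set all of whose points have
rotation vector~$v$. In particular, every ergodic measure
representing~$v$ is lost.
\end{corollary}

\begin{proof}
For such a set~$E$, both ends of the interval would be extreme points of
$\Conv\rho(E,\Phi_t)$. Every extreme point of this set is the rotation
vector of a point of~$E$ (\cite[Theorem~2.4]{MZ1}, see also
\cite[Lemma~1]{BCH}). So $E$ would contain points with different
rotation vectors.
\end{proof}

\section{Questions raised by the family}
\label{sec:questions}

Property~e) of \cite[Section~8]{BCH}, the Tal-Zanata property, states
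that $t\mapsto\Ex(\rho(t))$ is discontinuous somewhere between any two
parameters with different rotation sets. We have not decided it for the
families above. For homeomorphisms it can fail. The example follows
Kwapisz~\cite{K2} in attaching a transverse motion to a gap of a Denjoy
map, and~\cite{BCH} in using inverse limits to make the dependence on
the parameter continuous.

\begin{prop}
\label{prop:TZ}
There is a continuous family of torus homeomorphisms whose rotation sets
are the triangles with vertices $(0,0)$, $(\nu(t),0)$ and $(0,1)$, where
$\nu$ is positive, continuous and non-constant.
\end{prop}

\begin{proof}
Let $V\colon\R\to\R$ commute with unit translation, equal $1/2$ on
$[0,1/2]$, and be affine on $[1/2,1]$. The map $V_t=V+t$ is
non-decreasing, and $V_t\ge\id$ for $t\ge0$. Its rotation number
$\nu(t)$ is continuous~\cite{ALM}, with $\nu(0)=0$ and $\nu(1)=1$.
Restrict $t$ to a compact interval on which $\nu$ is positive and
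non-constant.

The backward orbits $(x_0,x_1,\dots)$ of $V_t$ form a connected set
which is totally ordered coordinatewise. So $\xi=\sum2^{-i-1}x_i$
identifies this set with~$\R$. By compactness, $x_0=\pi_t(\xi)$ is
continuous in $(t,\xi)$. The natural extension of $V_t$ becomes the
homeomorphism
\[
g_t(\xi)=\tfrac12\big(V_t(\pi_t(\xi))+\xi\big)\ \ge\ \xi,
\]
with rotation number $\nu(t)$. The restriction of $V_t$ to the
complement of $(0,1/2)+\Z$ is onto. By compactness again, some orbit of
$g_t$ therefore projects into this complement.

Choose continuous $1$-periodic functions $a$ and $\psi$ with values in
$[0,1]$, supported modulo one in $[0,1/4]$ and $[0,1/2]$ respectively,
with $a(1/8)=\psi(1/4)=1$. Let $\beta$ be $1$-periodic, equal to $2/3$
on $[0,1/4]$ and to $1$ at $1/2$, and affine on $[1/4,1/2]$ and
$[1/2,1]$. Define a lifted homeomorphism by
\[
(\xi,y)\mapsto\big(\xi',\ y+\psi(\pi_t(\xi'))\,\beta(y)\big),\qquad
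\xi'=\xi+a(y)\,(g_t(\xi)-\xi).
\]
Neither coordinate decreases. When $y\in[0,1/4]+\Z$, the first
coordinate advances at most to $g_t(\xi)$, and $\lfloor y\rfloor$ is
unchanged. Otherwise $\xi$ is unchanged, and $\lfloor y\rfloor$
increases by at most one. So the rotation set lies in the stated
triangle. The vertices $(0,0)$ and $(0,1)$ are realized by fixed points
with $y=1/2$. The third is realized on $y=1/8$ by the orbit found above.
\end{proof}

The following questions are left open by our method.
\begin{enumerate}[a)]
\item Can one take $\cT=[0,1]$ in Theorem~\ref{thm:main}, allowing
  irrational vertices? For a disk $B$ this would give a smooth family
  without the Tal-Zanata property.
\item Can the assumption that $D$ is dense in $\Ex(B)$ be dropped?
  Proposition~\ref{prop:split} creates vertices but never removes them.
\item Which patterns of extreme points occur for real-analytic
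  diffeomorphisms? Gates contain open sets of periodic points, so they
  are not available in that class.
\end{enumerate}

\end{document}
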